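\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Id}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\res}{res}

\begin{document}

\begin{center}
{\huge\bf Which Stokes manifolds are\\[4pt] cluster manifolds?}
\end{center}
\begin{center}
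Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\bf Abstract\end{center}
Bertola and Tarricone proved that the Stokes manifold of an $sl_2$ polynomial connection is a cluster manifold, compatibly with the Lie--Poisson structure. We determine how far this extends among generic wild character varieties of any rank and genus, with poles of any type, ramified or not. Let $d$ be the greatest common divisor of the multiplicities of the formal monodromy eigenvalues. If $d=1$, or the dimension is at most two, every component is a cluster manifold. In all other cases some component has no rational log-canonical coordinates at all. This already happens for polynomial connections of rank four.

\tableofcontents

\section{Introduction and results}

The monodromy and Stokes data of meromorphic connections on a Riemann surface form algebraic varieties, known as Stokes manifolds or wild character varieties. Their Poisson brackets were first computed by Flaschka and Newell \cite{FN} for polynomial equations of rank two. The general construction is due to Boalch \cite{Bo01,Bo07,Bo14}, and to Boalch and Yamakawa \cite{BY} for ramified poles.

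Fock and Goncharov \cite{FG} introduced cluster coordinates on spaces of local systems with flags. Bertola and Tarricone \cite{BT} proved that the Stokes manifold $\mathfrak S_K$ of an $sl_2$ polynomial connection of degree $K$ is a cluster manifold of type $A_{2K}$, and that its cluster bracket is the image of the Lie--Poisson bracket. They left higher rank for later work.

In higher rank much is known when the poles carry \emph{complete} flags. Cluster structures are constructed in \cite{STWZ,GS,SW}, and Goncharov and Kontsevich \cite{GK} treat stacks of framed Stokes data in general. For generic tame character varieties with one regular semisimple monodromy, the cell decompositions of Mellit \cite{Me} and Su \cite{Su} provide an open torus.

When exponential factors and eigenvalues are repeated, the poles carry only partial flags. The variety is then a degenerate symplectic leaf, and those constructions do not give it coordinates. For similar degenerate reductions of integrable systems, cluster coordinates are conjectured in \cite{BGMS}.

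The present paper decides the question for all multiplicities. We work with $GL_n$, and with semisimple formal monodromies whose eigenvalues are generic in the usual sense (Def.~\ref{def:generic}), so that the variety is smooth and affine. By \emph{log-canonical coordinates} on a connected symplectic variety $(X,\omega)$ we mean $\dim X$ rational functions $x_i$ which generate $\C(X)$ and satisfy $\omega=\sum_{i<j}\omega_{ij}\,\dd\log x_i\wedge\dd\log x_j$ with $\omega_{ij}\in\C$.

\medskip
\noindent{\bf Theorem.}\ {\it Let $\M$ be a non-empty generic wild character variety, of any rank and genus and with arbitrary irregular types. Let $d$ be the greatest common divisor of the multiplicities of the formal monodromy eigenvalues. The following are equivalent.
\begin{enumerate}
\item[(i)] Every connected component of $\M$ is a cluster manifold, whose cluster Poisson structure is the natural one up to a constant factor.
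\item[(ii)] Every connected component of $\M$ has log-canonical coordinates.
\item[(iii)] Either $d=1$ or $\dim\M\le2$.
\end{enumerate}
For polynomial connections, the natural symplectic form pulls back under the monodromy map to $-2\pi i$ times the Lie--Poisson form.}

\paragraph{Detailed description of results.}
Section \ref{sec:sympl} recalls the definitions and proves the last sentence of the Theorem (Prop.~\ref{prop:LP}) by a known residue argument.

In Section \ref{sec:red} we show that every component of $\M$ has a Zariski open subset symplectically isomorphic to a twisted character variety of a \emph{closed} surface,
\begin{equation}\label{twisted}
\X(\gamma,\rho,\zeta)=\Big\{(g_k,h_k)\in GL_\rho^{2\gamma}:\ \prod_{k=1}^\gamma[g_k,h_k]=\zeta\Id\Big\}\Big/PGL_\rho .
\end{equation}
Here $\rho$ divides $d$ and $\zeta$ is a primitive $\rho$-th root of unity. This is a multiplicative analogue of the theorems of King and Schofield \cite{KS,Sch} on vector bundles and quiver representations. For $\rho=1$ it expresses all the Stokes matrices as Laurent polynomials in coordinates with $\omega=\sum\dd\log g_k\wedge\dd\log h_k$.

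Section \ref{sec:cluster} extends such a torus to a cluster atlas. The argument also covers the manifolds $\mathfrak S_K$ of \cite{BT}, whose formal monodromy is not fixed, for every $sl_n$ (Cor.~\ref{cor:SK}).

Section \ref{sec:obs} proves the converse. The periods of $\omega$ on \eqref{twisted} determine a division algebra over the function field. Log-canonical coordinates would make this algebra the field of fractions of a quantum torus, and we show that this forces $\rho=1$ or $\gamma=1$. To find a component with $\rho>1$ we need an existence result for Stokes data, proved in Appendix \ref{app}.

Since $d$ divides $n$, condition (iii) always holds on the Riemann sphere in prime rank. For an example in rank four, let $K\ge3$, let $\xi\in\C^\times$ not be a root of unity, and consider $2\times2$ matrices $s_j$ with
\[
\begin{pmatrix}\Id&s_1\\0&\Id\end{pmatrix}
\begin{pmatrix}\Id&0\\s_2&\Id\end{pmatrix}\cdots
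\begin{pmatrix}\Id&0\\s_{2K+2}&\Id\end{pmatrix}
\begin{pmatrix}\xi\Id&0\\0&-\xi^{-1}\Id\end{pmatrix}=\Id ,
\]
modulo conjugation by $GL_2\times GL_2$. This matrix version of the variety of \cite{BT} has $d=2$ and dimension $8K-14$. It is non-empty by the proof of Prop.~\ref{prop:rho}, applied to the scalar version, and therefore fails (ii).

\section{Symplectic structure on Stokes data}\label{sec:sympl}

\paragraph{The two-form of a word.}
For invertible matrix functions $a,b$ and a word $W=a_1\cdots a_k$ put
\[
(a|b)=\tfrac12\Tr\big(a^{-1}\dd a\wedge\dd b\,b^{-1}\big),\qquad
\Omega(W)=\sum_{j=2}^k(a_1\cdots a_{j-1}|a_j).
\]
As in \cite{Se}, we multiply pairs consisting of a matrix and a two-form by the associative rule $(a,\theta)(b,\theta')=(ab,\theta+\theta'+(a|b))$. With $\hat a=(a,0)$ we have $\hat W:=\hat a_1\cdots\hat a_k=(W,\Omega(W))$. Two rules follow from the definition.
\begin{enumerate}
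\item[(R1)] The pairs $(\Id,\theta)$ are central, $\hat a^{-1}=\widehat{a^{-1}}$, and $\hat a\hat b=\widehat{ab}$ if $a$ or $b$ is constant. In particular, if $W=\Id$, cyclic permutations preserve $\Omega(W)$.
\item[(R2)] If the factors are block triangular, for matching block decompositions, then $\Omega(W)$ is the sum of the forms of the words made of their diagonal blocks.
\end{enumerate}

\paragraph{Stokes data.}
Let $\Sigma$ be a compact Riemann surface of genus $g_\Sigma$ with a finite non-empty set of marked points. At each of them, with local coordinate $z$, fix an \emph{irregular type}. This is a decomposition $\C^n=\bigoplus V_a$ into coordinate subspaces, together with distinct polynomials $q_a$ in a root of $z^{-1}$ without constant term. Continuation around the point must permute the $q_a$ and preserve $\dim V_a$. A Fuchsian point has the single exponent $q=0$.

The Stokes group of a direction is the unipotent group with Lie algebra $\bigoplus\mathrm{Hom}(V_b,V_a)$, summed over the pairs for which $e^{q_a-q_b}$ has maximal decay in that direction. The formal monodromy $\Lambda$ permutes the $V_a$ according to the continuation of the $q_a$. We take it semisimple. On a cycle of length $r$ we may then normalize its blocks to be $r-1$ identity matrices and one diagonal matrix.

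An index $c$ will stand for a marked point, a cycle at that point, and an eigenvalue of this diagonal matrix. We write $r_c$ for the length of the cycle, $q_c$ for one of its exponents, $\xi_c$ for the eigenvalue and $m_c$ for its multiplicity. Put $\alpha=(m_c)$ and $d=\gcd(m_c)$.

Let $R=R(\alpha,\xi)$ be the variety of solutions of
\begin{equation}\label{relation}
\prod_{k=1}^{g_\Sigma}[A_k,B_k]\ \prod_i C_i\,S_{i,1}\cdots S_{i,s_i}\,\Lambda_i\,C_i^{-1}=\Id .
\end{equation}
Here $A_k,B_k,C_i\in GL_n$, the $S_{i,j}$ range over the successive Stokes groups at the $i$-th point, and $\Lambda_i$ is fixed. Changes of basis give an action of $\mathbf G=GL_n\times\prod_cGL_{m_c}$, where the second factor consists of the block diagonal matrices commuting with the $\Lambda_i$. The \emph{wild character variety} $\M=\M(\alpha,\xi)$ is the affine quotient.

\begin{defn}\label{def:generic}
An integer vector $\nu$ with $0\le\nu_c\le m_c$ is \emph{admissible} if the sum of $r_c\nu_c$ over the indices at a marked point is the same for all marked points. Put $\chi_\xi(\nu)=\prod_c\big((-1)^{r_c-1}\xi_c\big)^{\nu_c}$. The pair $(\alpha,\xi)$ is \emph{generic} if the admissible $\nu$ with $\chi_\xi(\nu)=1$ are exactly $0$ and $\alpha$.
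\end{defn}

Taking determinants shows that the multiplicities $\nu$ of a subconnection satisfy $\chi_\xi(\nu)=1$. So in the generic case all solutions are irreducible, and $\mathbf G/\C^\times$ acts freely. We use the following result of \cite{Bo14,BY}, obtained by quasi-Hamiltonian reduction \cite{AMM}:
\emph{in the generic case $R\to\M$ is a principal $\mathbf G/\C^\times$-bundle over a smooth affine variety of the expected dimension, and the form $\Omega$ of the word \eqref{relation} is the pull-back of a symplectic form $\omega$ on $\M$.}

Counting parameters shows that $\dim\M-2$ is a quadratic form in $\alpha$.

The variety \eqref{twisted} is the case of one Fuchsian point with scalar monodromy. When non-empty it is connected, of dimension $2+\rho^2(2\gamma-2)$ \cite{HRV}. For $\gamma=0$ it is non-empty only if $\rho=1$. For $\rho=1$ it is a torus with $\omega=\sum\dd\log g_k\wedge\dd\log h_k$. For $\gamma=1$ each solution is conjugate to $(sP,tP')$, where $P,P'$ are the clock and shift matrices. With $x=s^\rho$ and $y=t^\rho$ this gives
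\begin{equation}\label{genusone}
\X(1,\rho,\zeta)=(\C^\times)^2,\qquad \omega=\tfrac1\rho\,\dd\log x\wedge\dd\log y .
\end{equation}

\paragraph{Triangular form of the Stokes data.}
Cut the circle of directions at a marked point into $l$ arcs, starting from a generic direction, so that the dominance order of the $e^{q_a}$ is constant on each open arc. Let $U_j$ be the group of all block triangular matrices with identity diagonal blocks for the order on the $j$-th arc. Let $S^{(j)}\in U_j$ be the ordered product of the Stokes matrices on that arc, taken half open.

The theorem of Loday-Richaud \cite{LR}, together with the absence of non-trivial global sections of the Stokes sheaf, says that the formulas
\begin{equation}\label{LR}
u_j=k_{j-1}^{-1}S^{(j)}k_j,\qquad k_0\in U_1,\quad k_j\in U_j\cap U_{j+1}\ (0<j<l),\quad k_l=\Lambda k_0\Lambda^{-1},
\end{equation}
define a bijection from the tuples $(S,k)$ onto $\prod U_j$. As a bijective morphism of affine spaces it is an isomorphism. By (R1) and (R2),
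\begin{equation}\label{LRhat}
\hat u_1\cdots\hat u_l\hat\Lambda=\hat k_0^{-1}\hat S_1\cdots\hat S_s\hat\Lambda\hat k_0 .
\end{equation}

\paragraph{Polynomial connections.}
Consider a holomorphic family of equations $\Psi'=A(z)\Psi$ with $A$ polynomial. Suppose that $A=GA_0G^{-1}+G'G^{-1}$, with $A_0$ fixed and $G\in GL_n(\C[[z^{-1}]])$ depending holomorphically on the parameters. The family lies in one coadjoint orbit. Writing $\delta$ for the differential in the parameters, its Lie--Poisson form is \cite[Sec.~2]{BT}
\[
\omega_{LP}=-\res_{z=\infty}\Tr(A\,\Xi\wedge\Xi)\,\dd z,\qquad \Xi=\delta G\,G^{-1}.
\]
We order directions by increasing $\arg z$. For a leading coefficient with simple spectrum the next statement is in \cite{Bo01,BT}. Krichever's argument \cite{Kr} needs no such hypothesis.

\begin{prop}\label{prop:LP}
The form of the word \eqref{relation} pulls back under the monodromy map to $-2\pi i\,\omega_{LP}$.
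\end{prop}
\begin{proof}
Take the arcs small. Locally in the parameters there are holomorphic families of solutions $\Psi_0,\dots,\Psi_l$, asymptotic to the formal solution in overlapping sectors around the endpoints of the arcs \cite{BV}. They satisfy $\Psi_j=\Psi_{j-1}u_j$ with $u_j\in U_j$, and $\Psi_l\Lambda=\Psi_0$.

The entire functions $f_j=\Tr(\delta A\wedge\delta\Psi_j\Psi_j^{-1})$ are asymptotic to $\Tr(\delta A\wedge\Xi)$. Since $\delta A=[\Xi,A]+O(z^{-2})$, the sum of their integrals over the corresponding arcs of a large circle tends to $-4\pi i\,\omega_{LP}$.

On the other hand $(\Psi^{-1}\delta\Psi)'=\Psi^{-1}\delta A\,\Psi$, so
\[
f_j-f_{j-1}=\partial_z\Tr\big(\Psi_{j-1}^{-1}\delta\Psi_{j-1}\wedge\delta u_j\,u_j^{-1}\big).
\]
The last trace decays exponentially along a ray in the overlap. By Cauchy's theorem the same sum therefore tends to $2\sum_j(\Psi_{j-1}(0)|u_j)$. By \eqref{LRhat} this is twice the form of \eqref{relation}.
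\end{proof}

\section{Reduction to a closed surface}\label{sec:red}

We place \eqref{relation} in a class of matrix equations in which an equation can be replaced by several smaller ones. The method combines Bruhat decompositions, as in \cite{Me}, with an induction in the spirit of matrix problems \cite{Dr}.

\subsection{Systems}

A \emph{letter} is a variable invertible block upper triangular matrix. Its rows and its columns are indexed by two finite sets, each with an ordered partition. By its \emph{blocks} we always mean the diagonal ones, which are square. A letter is \emph{full} if it has one block and \emph{proper} otherwise. A \emph{constant} is a matrix $\xi\epsilon$, with $\xi\in\C^\times$ and $\epsilon$ diagonal with entries $\pm1$.

An \emph{equation} is a relation $W=\Id$, where $W$ is a cyclic word in letters and constants. The columns of each factor and the rows of the next have the same index set, but their partitions need not be related.

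\begin{defn}
A \emph{system} $\cS$ is a finite set of equations, together with a matching of all the blocks of all the letters into pairs. Paired blocks have transposed index sets and are required to be inverse to each other. There are no other relations between letters. We write $R(\cS)$ for the variety of solutions and $\Omega(\cS)$ for the sum of the forms of the equations.

A solution is \emph{decomposable} if the rows and columns of all factors can be coloured red and blue, using both colours, so that adjacent factors agree, paired blocks agree, and no factor has a non-zero entry joining different colours.
\end{defn}

In such a colouring the number of red indices is constant along each equation. Identities between forms on $R(\cS)$ are meant after pull-back to any smooth family of solutions.

Suppose all constants are scalar. A \emph{gauge transformation} attaches a matrix function to each gap between consecutive letters, and replaces each letter $p$ by $k^{-1}pk'$, where $k,k'$ sit at its two ends. We require $k$ and $k'$ to be block triangular for the row and column partitions of $p$, and paired blocks to be transformed by the same two matrices.

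Gauge transformations preserve $\Omega(\cS)$. Indeed $\widehat{k^{-1}pk'}$ differs from $\hat k^{-1}\hat p\hat k'$ by a central element. By (R2) this is a sum of contributions of the blocks of $p$, and by (R1) paired blocks contribute opposite amounts.

\begin{lem}\label{lem:stokes}
Let $(\alpha,\xi)$ be generic. There is a system $\cS(\alpha,\xi)$ with no decomposable solution, whose variety of solutions is the product of $R(\alpha,\xi)$ with an irreducible variety, and whose form is pulled back from $R(\alpha,\xi)$. Apart from identity matrices, its constants are the scalars $\xi_c$, of sizes $m_c$.
\end{lem}
\begin{proof}
The main equation is \eqref{relation}, with each $S_1\cdots S_s\Lambda$ replaced by letters $u_1,\dots,u_{l-1}$ and $u_l\Lambda$. The blocks of $\Lambda$ are now variable. Each block of $u_1,\dots,u_{l-1}$ is paired with the full letter of an equation $g=\Id$.

For each cycle, with blocks $\Lambda_{(1)},\dots,\Lambda_{(r)}$, add the equations
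\[
\Lambda_{(1)}^{-1}\cdots\Lambda_{(r)}^{-1}\,x\,p\,x^{-1}=\Id,\qquad p_c^{-1}\xi_c=\Id .
\]
Here $x$ is full, and $p$ has one block $p_c$ of size $m_c$ for each eigenvalue on the cycle.

Three uniquely determined gauge transformations turn a solution into a point of $R(\alpha,\xi)$. The first is given by \eqref{LR}. The second is unipotent and diagonalizes each $p$. The third is block diagonal, normalizes $\Lambda$ and makes $x=\Id$. This proves the statements on the variety and the form.

In a decomposable solution both colours occur in the main equation. Let $\nu_c$ be the number of red rows of $p_c$. Then $\nu\ne0,\alpha$ is admissible, and the determinant of the red part of the main equation gives $\chi_\xi(\nu)=1$. This contradicts genericity.
\end{proof}

\subsection{The moves}

A move replaces $\cS$ by one of finitely many systems $\cS'$. Each comes with a morphism $\phi:R(\cS')\times F\to R(\cS)$, where $F$ is a smooth connected variety of free parameters. Surviving blocks keep their partners, and new blocks are paired as the notation indicates. An empty word is read as the constant $\Id$.

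\paragraph{1. Merging.}
If paired full letters lie in different equations $gW_1=\Id$ and $g^{-1}W_2=\Id$, replace both by $W_2W_1=\Id$. The map $\phi$ puts $g=W_2$.

\paragraph{2. Sliding.}
Let $h,h^{-1}$ be paired full letters. A subword $W$ containing neither of them may be moved from the immediate left of $h^{-1}$ to the immediate right of $h$, or back. This is the substitution $h\mapsto hW$.

\paragraph{3. Deleting.}
Replace $g\kappa g^{-1}$, with $g$ full and $\kappa$ a scalar constant, by $\kappa$. The matrix $g$ becomes a free parameter.

\paragraph{4. Resolving a constant.}
Let a non-scalar constant $\kappa$ occur in a subword $g\kappa g^{-1}$, or in an equation $\prod[g_k,h_k]\,\kappa=\Id$, where these letters are full. Replace $\kappa$ by a letter $p$ whose two blocks sit on the eigenspaces of $\kappa$. Add two one-letter equations equating these blocks to those of $\kappa$.

Then $p=u\kappa u^{-1}$ for a unique block triangular $u$ with identity blocks. The map $\phi$ replaces $g$ by $gu$ in the first case, and $g_k,h_k$ by $u^{-1}g_ku$, $u^{-1}h_ku$ in the second.

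\paragraph{5. Subdividing.}
Let $p$ be proper and followed by a constant $\kappa$. Collect its blocks into two consecutive groups, and use primes and double primes for the two diagonal parts. Replace $p\kappa$ by a product $p_1\cdots p_k$ of two-block letters with matching partitions. Add
\[
p'\kappa'(p_k')^{-1}\cdots(p_1')^{-1}=\Id
\]
and the same equation with double primes. The map $\phi$ puts $p=p_1\cdots p_k\kappa^{-1}$.

\paragraph{6. Cutting.}
Consider $pW_1\tilde pW_2=\Id$ with $p,\tilde p$ proper. For any solution, the column flag of $p$ and the image under $W_1$ of the row flag of $\tilde p$ have a common adapted basis. Thus $W_1=a\tilde a$, where $a,\tilde a$ are block triangular and their outer partitions match those of $p,\tilde p$. The two partitions of the middle index set record the relative position of the flags.

For each relative position, replace the equation by
\[
a^{-1}W_1\tilde a^{-1}=\Id,\qquad b\,\tilde b\,W_2=\Id,
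\]
together with the diagonal blocks of $pab^{-1}=\Id$ and $\tilde a\tilde p\tilde b^{-1}=\Id$. The latter are equations in full letters. The map $\phi$ puts $p=ba^{-1}$ and $\tilde p=\tilde a^{-1}\tilde b$.

\paragraph{7. Dissolving a triangle.}
Consider $p_1p_2p_3=\Id$ with two-block letters, and read subscripts modulo $3$. Write a solution as $p_i=f_{i-1}^{-1}f_i$, where the $f_i$ are bases of a space $V$. The first block of $p_i$ defines a subspace $V_i\subset V$, and $f_i$ is adapted to $V_i$ and $V_{i+1}$.

By the classification of triples of subspaces (the quiver $D_4$), $(V;V_1,V_2,V_3)$ is a direct sum of lines and of planes containing three distinct lines. Fix a model for each of the finitely many isomorphism classes that occur. Choose a generator of each line summand, and in each plane non-zero vectors $v_i\in V_i$ with $v_1+v_2+v_3=0$.

Let $\psi_i$ be the basis made of these generators and of $v_i,v_{i+1}$ from each plane. Put $w_i=\psi_{i-1}^{-1}\psi_i$ and $c_i=\psi_i^{-1}f_i$. Then
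\begin{equation}\label{triangle}
p_i=c_{i-1}^{-1}w_ic_i,\qquad
c_i=\begin{pmatrix}*&*&*&z_i\\0&*&0&*\\0&0&*&*\\0&0&0&*\end{pmatrix}.
\end{equation}
The four parts are the basis vectors lying in both $V_i$ and $V_{i+1}$, in $V_i$ only, in $V_{i+1}$ only, and in neither. Empty parts are omitted.

The matrix $c_i$ induces letters $c_i',c_i''$ on $V_i$, $V/V_i$, and letters $\tilde c_i',\tilde c_i''$ on $V_{i+1}$, $V/V_{i+1}$. Each diagonal star occurs in one letter without a tilde and in one with a tilde. Each other star occurs exactly once, and $z_i$ does not occur.

Each summand contributes at most one basis vector to $V_i$ and at most one to $V/V_i$, so we index these bases by summands. Then $w_i$ induces the identity on $V_i$. On $V/V_i$ it induces the constant $\epsilon_i$ equal to $1$ on lines and $-1$ on planes. Replace the triangle by the six equations
\[
p_i'(c_i')^{-1}\tilde c_{i-1}'=\Id,\qquad p_i''(c_i'')^{-1}\epsilon_i\,\tilde c_{i-1}''=\Id .
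\]
The map $\phi$ is \eqref{triangle}, with $z_1,z_2,z_3$ as free parameters.

\begin{lem}\label{lem:moves}
Every move has the following properties.
\begin{enumerate}
\item[(a)] The images of its maps $\phi$ cover $R(\cS)$, and their non-empty fibres are irreducible.
\item[(b)] $\phi^*\Omega(\cS)=\Omega(\cS')$.
\item[(c)] If $\cS'$ has a decomposable solution, so has $\cS$.
\item[(d)] The move is valid for all non-zero values of the scalars $\xi$ in the constants. Treating these as symbols, it preserves the product of $\xi^N$ over all constants, where $N$ is the size of the constant.
\item[(e)] Replacing every index by $e$ copies gives a move of the same kind. If the free parameters have the form $f\otimes\Id_e$, its map $\phi$ commutes with conjugation by $\Id\otimes GL_e$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Moves 1--3 give isomorphisms. In move 4 a fibre is parametrized by $u$, and in move 5 by $p_1,\dots,p_{k-1}$. In moves 6 and 7 every solution was written in the required form. There a fibre is a torsor under the automorphism group of a pair of flags or of a triple of subspaces. Such a group is the unit group of an algebra, hence connected.

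(b) For moves 1--3 use (R1); in move 2 the central factor between $\widehat{hW}$ and $\hat h\hat W$ appears once with each sign. In move 4, (R2) gives $\hat p=\hat u\hat\kappa\hat u^{-1}$, and the other central factors cancel in the same way.

In moves 5--7, (R2) shows that the equalities
\[
\hat p\hat\kappa=\hat p_1\cdots\hat p_k;\qquad
\hat p\hat a=\hat b,\quad \hat{\tilde a}\hat{\tilde p}=\hat{\tilde b};\qquad
\hat p_i=\hat c_{i-1}^{-1}\hat w_i\hat c_i
\]
hold once the right sides are multiplied by the forms of the added smaller equations. Substitute them into the old equation. In move 6 use also that $\hat W_1$ is $\hat a\hat{\tilde a}$ times the form of $a^{-1}W_1\tilde a^{-1}$. In move 7 use $w_1w_2w_3=\Id$.

(c) In moves 1, 2, 4, 5 and 6 the old letters are products of colour-preserving matrices whose colourings match. In move 6 the block equations identify the two colourings of the middle index set. In move 4 the matrix $u$ preserves colours by its uniqueness. In move 3 choose $g$ to be a permutation matrix and colour its columns accordingly.

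In move 7 the pairings link the three occurrences of a line summand in a cycle. They link the occurrence of a plane in $V_i$ to its occurrences in $V/V_{i\pm1}$, which gives one cycle of length six. So every summand has one colour. The pairings also give each column of $c_i$ one colour. With $z_i=0$, all matrices in \eqref{triangle} preserve colours.

Finally, each new equation has an index set whose colours pass to the old system. Hence both colours still occur.

(d) and (e) are read off from the formulas. Note that the eigenvalues $\pm\xi$ in move 4 are distinct for every $\xi$.
\end{proof}

\subsection{The reduction}

\begin{lem}\label{lem:algo}
Whatever cases are selected in moves 6 and 7, finitely many moves turn a system into independent equations $\prod_{k=1}^\gamma[g_k,h_k]=\zeta\Id$ in full letters, with $\gamma\ge0$.
\end{lem}
\begin{proof}
We treat the sizes $N$ in decreasing order. At stage $N$ the larger equations already have the stated form, so every full letter of size $N$ is paired with a full letter. After merging, such pairs lie within single equations. Consider one equation of size $N$. All auxiliary equations created below are smaller.

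\emph{Case 1: there is no proper letter.} As in the classification of surfaces, slides turn
\[
W_0\,g\,W_1\,h\,W_2\,g^{-1}W_3\,h^{-1}W_4\quad\text{into}\quad[g,h]\,W_0W_3W_2W_1W_4 .
\]
So we reach $\prod[g_k,h_k]\,W=\Id$ with no interlaced pairs in $W$. Delete innermost pairs of $W$ as long as possible. Either $W$ becomes a scalar and we are done, or move 4 applies and creates a proper letter.

\emph{Case 2: there are both proper and full letters.} Write the equation as $pW=\Id$ with $p$ proper. Choose a pair $g,g^{-1}$ in $W$ with the shortest subword $W_1$ between them.
\begin{itemize}
\item If $W_1$ contains a proper letter $\tilde p$, cut at $p,\tilde p$. This separates $g$ from $g^{-1}$, and we merge along them.
\item If $W_1$ is constant, either delete the pair, or apply move 4 and then the first item.
\item Otherwise $W_1$ contains a full letter $h$, whose partner lies outside $gW_1g^{-1}$. Subdivide $p$ into two letters, so that the equation reads $p_2Wp_1=\Id$. Slide the subword lying between $h^{-1}$ and the end of this word which is away from $g$. Exactly one of $p_1,p_2$ now lies between $g$ and $g^{-1}$, and the first item applies.
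\end{itemize}
Each time we lose a pair of full letters and keep a proper letter. Repeating this leads to the last case.

\emph{Case 3: all letters are proper.} Subdivide so that there are no constants, at least three letters, and two blocks in each letter. If there are more than three letters, cut with $W_1$ a single letter. This splits off a triangle and shortens the equation. When only triangles remain, dissolve them.
\end{proof}

\begin{thm}\label{thm:red}
Let $\cS$ be a system with no decomposable solution, whose constants are scalars $\xi_j$ of sizes $N_j$. Let $\pi:R(\cS)\to\M$ be a surjective morphism with irreducible fibres onto a smooth symplectic variety, such that $\pi^*\omega=\Omega(\cS)$.

For each component $X$ of $\M$ there is a sequence of moves ending in a single equation $\prod_{k=1}^\gamma[g_k,h_k]=\zeta\Id$ and inducing a symplectic open embedding $\X(\gamma,\rho,\zeta)\hookrightarrow X$. The size $\rho$ divides every $N_j$, and
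\begin{equation}\label{zeta}
\zeta=\pm\prod_j\xi_j^{-N_j/\rho}
\end{equation}
is a primitive $\rho$-th root of unity. Formula \eqref{zeta} persists, with the same sign, if the same moves are applied with other values of the $\xi_j$.
\end{thm}
\begin{proof}
Suppose a morphism has irreducible non-empty fibres, and its image contains the generic point of a component $Z$ of the target. The fibre over that point is geometrically irreducible. Its closure is a component of the source, in whose function field $\C(Z)$ is algebraically closed.

Apply this to $\pi$, and then to each move of Lemma \ref{lem:algo}, selecting the cases by Lemma \ref{lem:moves}(a). We obtain a component $\cZ$ of the final variety of solutions and a dominant morphism $\Phi:\cZ\times F\to X$. The field $\C(X)$ is algebraically closed in $\C(\cZ\times F)$.

The final system has solutions, and none is decomposable. So it has one equation, since independent equations could be coloured differently. Determinants give $\zeta^\rho=1$. If $\zeta$ had smaller order there would be block diagonal solutions. Thus $\zeta$ is primitive, and $\cZ$ is the whole $PGL_\rho$-bundle over $\X=\X(\gamma,\rho,\zeta)$.

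By Lemma \ref{lem:moves}(d), $\pm\zeta^{-1}$ is a monomial in the symbols $\xi_j$ whose $\rho$-th power is $\prod\xi_j^{N_j}$. This gives $\rho\mid N_j$ and \eqref{zeta}.

By Lemma \ref{lem:moves}(b), $\Phi^*\omega$ is the pull-back of the symplectic form of $\X$. Where $\Phi$ is a submersion we have $\ker\dd\Phi=\ker\Phi^*\omega$, which is the tangent space to the fibre of $\cZ\times F\to\X$. These fibres are connected, so $\Phi$ descends to a dominant symplectic morphism $\X\to X$. It is \'etale, and it is birational because $\C(X)$ is algebraically closed in $\C(\X)$. By Zariski's main theorem it is an open embedding.
\end{proof}

By Lemma \ref{lem:stokes} this applies to every generic wild character variety, with $\rho\mid d$. If $\rho=1$ then $\cZ=\X$, and fixing the free parameters gives a section of $R\to\M$ over this torus.

\section{The cluster structure}\label{sec:cluster}

A \emph{seed} is a list of functions $Y_i$, some declared mutable, together with a skew-symmetric integer matrix $B$. Mutation at a mutable index $k$ changes $B$ by the usual rule and puts, as in \cite{BT},
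\begin{equation}\label{mut}
Y_k'=Y_k^{-1},\qquad Y_i'=Y_i\,Y_k^{[B_{ik}]_+}(1+Y_k)^{-B_{ik}}\quad(i\ne k).
\end{equation}

\begin{defn}
A connected smooth affine symplectic variety $X$ is a \emph{cluster manifold} if it carries a mutation class of seeds with the following properties.
\begin{enumerate}
\item In each seed the $Y_i$ are, up to constant factors, generators of the character lattice of an open torus in $X$.
\item In each seed $\{Y_i,Y_j\}=\varkappa B_{ij}Y_iY_j$, with a fixed $\varkappa\neq0$.
\item These tori cover $X$ up to codimension two.
\end{enumerate}
\end{defn}

The regular functions on $X$ are then exactly those which are Laurent polynomials in every seed. The $Y_i$ may satisfy monomial relations. These fix the Casimirs, so that each torus is a symplectic leaf of the usual cluster Poisson torus.

The idea of reading mutations from the divisors outside a torus is due to Gross, Hacking and Keel \cite{GHK}; see also \cite{Co}. We prove the version that we need.

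\begin{prop}\label{prop:cluster}
Let $X$ be connected, smooth, affine and symplectic. If it contains an open torus $T$ on which $\omega=\sum\dd\log x_i\wedge\dd\log y_i$ for a basis of characters, then $X$ is a cluster manifold.
\end{prop}
\begin{proof}
Write the bracket of characters as $\{z^a,z^b\}=\langle a,b\rangle z^az^b$. The form $\langle\,,\rangle$ is unimodular.

\emph{The torus attached to a divisor.} Let $D\subset X\setminus T$ be a prime divisor. Some character is not a unit along $D$, since otherwise $D$ would meet $T$. So $\ord_Dz^a=m\langle a,e\rangle$ with $m\ge1$ and $e$ primitive. Choose a symplectic basis with $y_1=z^e$ and $\ord_Dx_1=m$, the other basis elements being units along $D$.

The residue $\pm m\,\dd\log y_1|_D$ of $\omega$ vanishes. Hence a constant multiple $Y_D$ of $y_1$ equals $-1$ on $D$. The top power of $\omega$ is $1+Y_D$ times a form with at most a simple pole along $D$. It does not vanish, so $\ord_D(1+Y_D)=1$.

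Replacing $x_1$ by the unit $x_1(1+Y_D)^{-m}$ gives a birational symplectic map to a torus, defined at the generic point of $D$. It is therefore an isomorphism there, and identifies $D$ with $\{Y_D=-1\}$. Consequently, if $f=\sum_ix_1^if_i$ is regular on $X$, then $(1+Y_D)^{m|i|}$ divides $f_i$ for $i<0$.

It follows that $f$ is regular on the torus $T_D$ with characters
\[
z'^a=z^a(1+Y_D)^{-\langle a,e\rangle}.
\]
The resulting morphism $T_D\to X$ is birational and symplectic, hence an open embedding. If $m\ge2$, every $f$ would restrict on $\{Y_D=-1\}\subset T_D$ to a function independent of $x_1'$, which is impossible. Thus $m=1$, and $T_D$ contains the generic point of $D$.

\emph{The seeds.} As mutable variables take the $Y_{D_j}$, for all prime divisors $D_j$ outside $T$. As frozen variables take a basis of characters. Let $e_i$ be the exponent of $Y_i$ and put $B_{ij}=\langle e_i,e_j\rangle$.

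The functions \eqref{mut} are constant multiples of characters of $T'=T_{D_k}$, with exponents $e_k'=-e_k$ and $e_i'=e_i+[B_{ik}]_+e_k$. These generate the lattice, and their pairings form the mutated matrix. We must check that the mutable ones are the functions attached to the divisors outside $T'$.

One such divisor is the closure of $\{Y_k=-1\}\subset T$, and its function is $Y_k^{-1}$. The others are the $D_j$ with $j\ne k$.

On $D_j$ the function $Y_k$ is not identically $-1$. Otherwise, working in $T_{D_j}$, we would get $Y_k=Y_j^{\pm1}$. The plus sign gives $D_j=D_k$. The minus sign gives $\ord_{D_j}z'^a=2\langle a,e_j\rangle$, which contradicts $m=1$ for $T'$.

Since $\ord_{D_j}Y_k=-B_{jk}$, we conclude that $\ord_{D_j}(1+Y_k)=-[B_{jk}]_+$. Hence $\ord_{D_j}z'^a=\langle a,e_j'\rangle$. Also $Y_j'/Y_j$ equals $1$ on $D_j$, whatever the sign of $B_{jk}$. So $Y_j'$ is the function attached to $D_j$.

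The construction can therefore be iterated. Already $T$ and the $T_{D_j}$ cover $X$ up to codimension two.
\end{proof}

\begin{proof}[Proof of (iii)$\,\Rightarrow$(i)$\,\Rightarrow$(ii)]
Under (iii), Theorem \ref{thm:red} gives $\rho=1$ or $\gamma=1$ for each component. Apply Prop.~\ref{prop:cluster}, after multiplying $\omega$ by $\rho$ in the case \eqref{genusone}. For (ii), take a basis of characters of a cluster torus.
\end{proof}

\paragraph{The manifolds $\mathfrak S_K$.}
For $sl_n$, the manifold $\mathfrak S_K$ consists of the solutions of $S_1\cdots S_{2K+2}\Lambda=\Id$. Here the $S_j$ are alternately upper and lower unitriangular, and $\Lambda=\diag(\lambda_a)\in SL_n$ is variable. The form $\mathcal W_K$ of this word is symplectic, and the $\log\lambda_a$ generate conjugation by the diagonal torus \cite{Bo07,BT}. Cluster structures in this complete flag situation go back to \cite{STWZ,SW}. We include it to recover the setting of \cite{BT}.

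\begin{cor}\label{cor:SK}
For all $n$ and $K\geq1$, the variety $\mathfrak S_K$ is a cluster manifold. The form $\mathcal W_K$ is log-canonical in every seed, and its bracket differs from the cluster bracket only between frozen variables. For $n=2$ the two brackets agree.
\end{cor}
\begin{proof}
Use the letters $S_1,\dots,S_{2K+1},S_{2K+2}\Lambda$. Fix the unit diagonal entries by one-letter equations, and add the equation $\prod_ax_a\lambda_a^{-1}x_a^{-1}=1$ of size one. The latter excludes decomposable solutions.

Gauging $x_a$ to $1$ maps the solutions onto $\mathfrak S_K$ with torus fibres. The form of the system is the pull-back of
\[
\omega=\mathcal W_K+\vartheta,\qquad \vartheta=\tfrac12\sum_{a<b}\dd\log\lambda_a\wedge\dd\log\lambda_b .
\]
A null vector of $\omega$ is tangent to the torus orbit. It then annihilates all $\dd\lambda_a$, so it is null for $\mathcal W_K$ and vanishes. Thus Theorem \ref{thm:red} applies, with $\rho=1$, and so does Prop.~\ref{prop:cluster}.

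The $\lambda_a$ are units. Hence they are monomials in every seed, and commute with the mutable variables because $\ord_D\lambda_a=0$. So subtracting $\vartheta$ does not change the Hamiltonian fields of the mutable variables. For $n=2$ we have $\vartheta=0$.
\end{proof}

\section{The obstruction to log-canonical coordinates}\label{sec:obs}

We use the following standard facts about the Brauer group of a smooth connected variety $X$ \cite{CTS}.
\begin{itemize}
\item The map $\Br(X)\to\Br(\C(X))$ is injective.
\item There is a natural map $H^2(X,\Q/\Z)\to\Br(X)$. It sends the topological obstruction to lifting a $PGL_\rho$-bundle to $SL_\rho$ to the Brauer class of the bundle.
\item Let $x,y$ be units with classes $[x],[y]\in H^1(X,\Z)$, and let $k/m$ be in lowest terms. The same map sends $\frac km[x]\cup[y]$ to the class of a \emph{symbol algebra} $u^m=x$, $v^m=y$, $uv=\varepsilon vu$, with $\varepsilon$ a primitive $m$-th root of unity. Over the rational function field $\C(x,y)$ this class has order $m$.
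\end{itemize}

\subsection{Closed surfaces}

Let $\gamma\ge1$ and let $\cZ\to\X=\X(\gamma,\rho,\zeta)$ be the $PGL_\rho$-bundle of solutions. Write $b_\X$ for its Brauer class.

\begin{lem}\label{lem:period}
The class $b_\X$ has order $\rho$. The class $[\omega]/(2\pi i)^2$ is rational, and $b_\X$ is the image of an integer multiple of it.
\end{lem}
\begin{proof}
Setting $g_k=h_k=\Id$ for $k>1$ embeds the torus \eqref{genusone} in $\X$. There $b_\X$ is the class of a symbol algebra of degree $\rho$ in $x,y$. This proves the first claim.

We next show that the periods of $\Omega$ on $\cZ$ lie in $4\pi^2\Z$. The form $\eta(a)=\frac16\Tr(a^{-1}\dd a)^3$ has periods in $4\pi^2\Z$ on $SL_\rho$, and it satisfies the Polyakov--Wiegmann identity $\eta(ab)=\eta(a)+\eta(b)-\dd(a|b)$. So the form $\Omega$ of the word $\mu=\prod[g_k,h_k]$, defined on all of $GL_\rho^{2\gamma}$, satisfies $\dd\Omega=-\mu^*\eta$.

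As $SL_\rho$ is $2$-connected, a two-cycle in $\cZ$ is homologous in $GL_\rho^{2\gamma}$ to a cycle of tuples of matrices $\diag(s,1,\dots,1)$. On such tuples $\mu=\Id$, and $\Omega$ has periods in $4\pi^2\Z$. The map $\mu$ sends the homology between the two cycles to a three-cycle of $SL_\rho$ relative to a finite set. Stokes' theorem gives the assertion.

Let $w\in H^2(\X,\Q/\Z)=\mathrm{Hom}(H_2(\X,\Z),\Q/\Z)$ be the obstruction class. It is the transgression in the exact sequence
\[
H_2(\cZ,\Z)\longrightarrow H_2(\X,\Z)\longrightarrow H_1(PGL_\rho,\Z)\cong\tfrac1\rho\Z/\Z .
\]
So the period map of $\omega/(2\pi i)^2$, taken modulo $\Z$, factors through $w$. By \eqref{genusone} it takes the value $1/\rho$. Hence it equals $w$ times a unit of $\Z/\rho$.
\end{proof}

\begin{thm}\label{thm:no}
If $\rho\ge2$ and $\gamma\ge2$, then $\X(\gamma,\rho,\zeta)$ has no log-canonical coordinates.
\end{thm}
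\begin{proof}
Let $\mathcal D$ be the algebra of $PGL_\rho$-equivariant rational maps from $\cZ$ to $\rho\times\rho$ matrices. It is central simple of degree $\rho$ over $\C(\X)$, has class $b_\X$, and contains $g_k,h_k$. Since its class has order $\rho$, it is a division algebra.

Suppose $x_1,\dots,x_{2N}$ are log-canonical coordinates. On an open set where they are units, the rational class $[\omega]/(2\pi i)^2$ is a complex, hence a rational, combination of the $[x_i]\cup[x_j]$. After an invertible monomial change of coordinates it is a rational combination of the $[x_{2l-1}]\cup[x_{2l}]$. By Lemma \ref{lem:period}, $\mathcal D$ is Brauer equivalent to a tensor product of symbol algebras
\[
u_{2l-1}^{n_l}=x_{2l-1},\qquad u_{2l}^{n_l}=x_{2l},\qquad u_{2l-1}u_{2l}=\varepsilon_lu_{2l}u_{2l-1}\qquad(n_l\ge1).
\]
This product is a central localization of the twisted Laurent polynomial ring in the $u_i$, which is a domain. So it is a division algebra, and therefore isomorphic to $\mathcal D$.

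Adjoin the corresponding roots $s_i$ of the $x_i$, and represent $u_i$ as $s_i$ times a constant $\rho\times\rho$ matrix. Then $g_k,h_k$ become matrix functions of $s$, forming a point of $\cZ$ over the generic point of $\X$. We may compute $\omega$ from them. The derivations $\partial_i=s_i\,\partial/\partial s_i$ satisfy $\partial_iu^a=a_iu^a$.

Order the exponents $a\in\Z^{2N}$ lexicographically and expand in iterated Laurent series. Every non-zero $g\in\mathcal D$ is a constant times $u^{v(g)}(1+\cdots)$, where $v:\mathcal D^\times\to\Z^{2N}$ is a homomorphism and the dots denote terms with positive exponents. Thus
\[
g^{-1}\partial_ig=v_i(g)+\cdots,\qquad \partial_ig\,g^{-1}=v_i(g)+\cdots .
\]
The trace of $u^a$ is a constant multiple of $s^a$. So the constant term of $\omega(\partial_i,\partial_j)$ is computed as if $g_k$ and $h_k$ were scalar monomials:
\[
\omega(\partial_i,\partial_j)=\rho\sum_{k=1}^\gamma\big(v_i(g_k)v_j(h_k)-v_j(g_k)v_i(h_k)\big)+\cdots .
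\]
The left side is constant, so the dots vanish and $\omega$ has rank at most $2\gamma$. But its rank is $2+\rho^2(2\gamma-2)>2\gamma$.
\end{proof}

\subsection{Divisible multiplicities}

Theorem \ref{thm:red} gives only $\rho\mid d$, so we must still show that $\rho>1$ occurs. Let $(\alpha,\xi)$ be generic with $\M\ne\emptyset$, and put $\beta=\alpha/d$. We may assume that there are at least two marked points, since adding a Fuchsian point with trivial monodromy changes neither $\M$ nor $d$.

\begin{prop}\label{prop:sat}
There is a generic pair $(\beta,\xi')$, with the same exponents $q_c$, for which $\M(\beta,\xi')$ is non-empty.
\end{prop}

The proof is in Appendix \ref{app}.

\begin{prop}\label{prop:rho}
If $d>1$ and $\dim\M>2$, then Theorem \ref{thm:red} gives $\rho>1$ for some component of $\M$.
\end{prop}
\begin{proof}
Apply Theorem \ref{thm:red} to $\cS(\beta,\xi')$. The final equation has size one and constant $1$. Its genus satisfies $2\gamma-2=(\dim\M-2)/d^2>0$.

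Now apply the same moves with the eigenvalues $\xi$, and with every index replaced by $d$ copies. The initial system becomes $\cS(\alpha,\xi)$. The final equation has size $d$, and by \eqref{zeta} its constant is
\[
\zeta=\chi_{\xi'}(\beta)/\chi_\xi(\beta)=\chi_\xi(\beta)^{-1}.
\]
By genericity this is a primitive $d$-th root of unity.

Lemma \ref{lem:moves}(e) and the uniqueness of the gauges in Lemma \ref{lem:stokes} give a $GL_d$-equivariant morphism from the solutions of the final equation to $R(\alpha,\xi)$. It descends to a morphism from $\X=\X(\gamma,d,\zeta)$ to some component $X$ of $\M$.

Let $b_X$ be the Brauer class of the $PGL_n$-bundle on $X$ associated with $R\to\M$. The pull-back of this bundle to $\X$ is induced by $g\mapsto\Id_{n/d}\otimes g$. So $b_X$ pulls back to $b_\X\ne0$. If $\rho$ were $1$ for $X$, then $R\to\M$ would have a section over an open torus in $X$, and $b_X$ would vanish.
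\end{proof}

\begin{proof}[Proof of (ii)$\,\Rightarrow$(iii)]
Suppose $d>1$ and $\dim\M>2$. By Prop.~\ref{prop:rho} some component contains an open set $\X(\gamma,\rho,\zeta)$ with $\rho\ge2$. Its dimension forces $\gamma\ge2$. By Theorem \ref{thm:no} this component has no log-canonical coordinates.
\end{proof}

\section{Conclusion and outlook}

Theorems \ref{thm:red} and \ref{thm:no} and Prop.~\ref{prop:cluster} give an alternative for each component of a generic wild character variety: it is either a cluster manifold or has no log-canonical coordinates.

We have not proved that $\M$ is connected, which is why the Theorem is stated for components. Connectedness is known in the tame case \cite{HLRV}. We have also not treated non-generic or non-semisimple formal monodromy, or groups outside type $A$. Finally, our seeds come from a recursive procedure, and we do not have a closed formula for their quivers like the one found in \cite{BT}.

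\appendix
\section{Proof of Prop.~\ref{prop:sat}}\label{app}

Call a real vector $\ell=(\ell_c)$ \emph{general} if the integer vectors orthogonal to it are exactly the multiples of $\beta$. Such vectors are dense in $\beta^\perp$ and have distinct entries. As there are at least two indices $c$, the entries can be chosen outside any given finite set.

It suffices to find $\xi'$ with $(\log|\xi_c'|)$ general and $R(\beta,\xi')\neq\emptyset$, because genericity is then automatic. If $g_\Sigma\ge1$, choose the arguments of the $\xi'_c$ so that $\chi_{\xi'}(\beta)=1$, and use that every matrix of determinant one is a commutator. From now on $\Sigma=\mathbb P^1$.

\paragraph{Higgs fields.}
Put $\lambda_c=i\ell_c/4\pi$. Consider meromorphic Higgs fields with poles only at the marked points. We say that such a field has \emph{type} $\nu$ if, formally at each marked point, it is the direct sum over $c$ of the push-forwards under $z=t^{r_c}$ of rank $\nu_c$ fields
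\[
\Big(\tfrac12\dd q_c+\lambda_c\frac{\dd t}t\Big)\Id+\text{holomorphic}.
\]

The wild non-abelian Hodge correspondence \cite{BB,Mo}, in the form that allows ramification, matches stable good filtered connections and Higgs bundles of degree zero. It halves the exponents, and transforms weights and residues by Simpson's table \cite{Si}, preserving the Jordan types of the nilpotent parts. We need the following special case, for general $\ell$ and up to signs fixed by conventions.
\begin{enumerate}
\item[(H1)] An irreducible connection in $R(\nu,\xi')$ with $\log|\xi_c'|=\ell_c$ gives a Higgs field of type $\nu$.
\item[(H2)] An irreducible Higgs field of type $\nu$ gives a point of $R(\nu,\xi')$, for some $\xi'$ with $\log|\xi_c'|=\ell_c$.
\end{enumerate}
In (H1) one uses the Deligne--Malgrange filtration. In (H2) one gives each summand a single parabolic weight, chosen so that the total degree is zero. In both cases irreducibility implies stability.

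\paragraph{A rational surface.}
We use a surface of the kind considered in \cite{KoSo,Ra}. Start from the ruled surface compactifying $T^*\mathbb P^1$. The form $\sigma=\dd y\wedge\dd z$ has no zeros and has a double pole on the section at infinity.

For each cycle, with exponent $q$ and length $r$, introduce $t,u$ by
\[
z=t^r,\qquad y\,\dd z=\tfrac12\dd q+u\,\frac{\dd t}t,\qquad\text{so that}\quad \sigma=\dd u\wedge\frac{\dd t}t .
\]
The order of vanishing at $t=0$ is a divisorial valuation. The $r$ determinations of $q$ are distinct, so no non-trivial deck transformation fixes it. Hence, on a model containing the corresponding divisor, $(t,u)$ are local coordinates at all but finitely many points of that divisor.

Blow up the centres of these valuations until all the divisors appear. Each centre has multiplicity at least two on the polar divisor of $\sigma$, because $\sigma$ has no pole on any exceptional divisor over a point of smaller multiplicity. So every exceptional curve so far is a pole of $\sigma$.

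Choose a general $\ell$ such that each $u=\lambda_c$ is a point where $(t,u)$ are coordinates. Blow up these points, obtaining a surface $S$ with new exceptional curves $E_c$. Let $P$ be the polar divisor of $\sigma$ on $S$, and let $F_i$ be the strict transforms of the fibres over the marked points. By construction:
\begin{itemize}
\item $P\sim-K_S$, and its support is a tree of smooth rational curves;
\item every $E_c$, every $F_i$ and every other fibre meets $P$;
\item the $E_c$, the $F_i$ and the components of $P$ generate $\mathrm{Pic}(S)$.
\end{itemize}
Since $S$ is rational, $h^1(\cO_P)=1$. Since $H^1(P,\Z)=0$, the exponential sequence shows that $\mathrm{Pic}(P)$ is torsion free.

Along $E_c\setminus P$ we have coordinates $(t,u')$ with $y\,\dd z=\frac12\dd q_c+\lambda_c\,\dd t/t+u'\dd t$. So the spectral curve of a Higgs field of type $\nu$ is an effective divisor $C$ with
\begin{equation}\label{spectral}
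C\cap P=\emptyset,\qquad C\cdot F_i=0,\qquad C\cdot E_c=\nu_c .
\end{equation}
Conversely, if $C$ is an integral curve satisfying \eqref{spectral}, multiplication by $y\,\dd z$ on the push-forward of $\cO_C$ is an irreducible Higgs field of type $\nu$. The residue theorem on $C$ gives $\sum\nu_c\lambda_c=0$, so $\nu$ is a positive multiple of $\beta$.

\paragraph{Dividing the spectral curve.}
Multiply the $\xi_c$ by positive numbers so that $\log|\xi_c|=\ell_c$. This changes neither $\chi_\xi(\beta)$ nor the value of \eqref{zeta}. So the pair stays generic, and by Theorem \ref{thm:red} the variety stays non-empty. By (H1) there is a divisor $C$ satisfying \eqref{spectral} with $\nu=d\beta$.

The lattice $\mathrm{Pic}(S)$ is unimodular, and the intersection numbers of $C$ with its generators are divisible by $d$. Hence $C\sim dL$ for some class $L$. Then $L\cdot K_S=0$, and $L|_P$ is torsion, hence trivial. This gives the exact sequence
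\begin{equation}\label{seq}
0\to\cO(L+K_S)\to\cO(L)\to\cO_P\to0 .
\end{equation}

Let $C_1$ be an integral component of $C$. By the residue argument $C_1\sim kL$ with $k\ge1$. We claim that some member of $|L|$ is disjoint from $P$.
\begin{itemize}
\item If $L^2<0$, adjunction gives $k^2L^2\ge-2$. So $k=1$, and we take $C_1$.
\item If $L^2=0$, note that $H^2(L+K_S)=H^0(-L)^*=0$. Then \eqref{seq} gives $h^1(L)\ge1$. Also $h^2(L)=0$, so Riemann--Roch gives $h^0(L)\ge2$, and hence $h^0(C_1)\ge k+1$. But $\cO_{C_1}(C_1)$ has degree zero, so $h^0(C_1)\le2$. Again $k=1$.
\item If $L^2>0$, then $L$ is nef and big, and $H^1(L+K_S)=0$ by Kawamata--Viehweg vanishing. So the section $1$ of $\cO_P$ lifts in \eqref{seq}.
\end{itemize}
Such a member satisfies \eqref{spectral} with $\nu=\beta$. It is integral, because each of its components accounts for a positive multiple of $\beta$. Now (H2) gives the required $\xi'$. \hfill$\blacksquare$

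\end{document}
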